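\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem*{result*}{Main Result}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\m}{\mathfrak m}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\title{Hilbert's Fourth Problem on Closed Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a closed manifold, Hilbert's fourth problem asks for all Finsler metrics, reversible or not, whose geodesics are straight lines in suitable local coordinates. We solve it in every dimension for metrics of class $C^{1,\alpha}$. The manifold is a spherical space form, a flat manifold, or a quotient of a strictly convex domain, and in the last case {\it the metric is a combination of the Funk metric and its reverse, plus a closed $1$-form}. In particular, Hilbert geometries are the only reversible solutions whose fundamental group is not virtually abelian, and solutions of class $C^2$ exist only on space forms.
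\end{abstract}
\maketitle

\section{Introduction}

In 1996 Almgren asked \'Alvarez Paiva whether a variational problem whose extremals are straight lines must be reversible up to the addition of a differential. Asymmetric norms and Funk metrics show that it need not be. However, Berck in dimension two and then \'Alvarez Paiva~\cite{AP13} in all dimensions found that on the sphere it must. This began a programme of solving Hilbert's fourth problem on closed manifolds, with the following outcome.

\begin{theorem*}[\'Alvarez Paiva \cite{AP13,AP21}, \'Alvarez Paiva and Barbosa Gomes \cite{AB}]
Let $F$ be a smooth Finsler metric with the same unparametrized geodesics as a closed space form. In positive curvature, $F$ is a reversible metric plus an exact form. In zero curvature, it is a flat metric plus a closed form. In negative curvature, if $F$ is reversible or the dimension is at most three, it is a multiple of the hyperbolic metric plus a closed form.
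\end{theorem*}

Here the lines are assumed to be those of a space form, but closed manifolds with a flat projective structure are far more numerous. It is remarked in~\cite{AP21} that none of the others is known to carry a $C^2$ projective metric, and that the essentially non-reversible examples on closed manifolds seem to be flat. The aim of this paper is to settle the problem with no assumption on the projective structure, and in a class of metrics wide enough to contain Hilbert's own examples, which in general are not $C^2$.

To state the result, we call $F:TM\to[0,\infty)$ a {\it Finsler metric of class $C^{1,\alpha}$} if it is locally $C^{1,\alpha}$ off the zero section and restricts to a strictly convex, possibly asymmetric norm on each tangent space. It is {\it projective} if $M$ is covered by charts in which the locally shortest curves are exactly the straight segments.

The Funk metric of a bounded convex domain $\Omega\subset\R^n$ has unit ball $\Omega-x$ at the point $x$. Projective maps change it by exact forms (see~\cite{Fa}), and so they translate its co-discs $(\Omega-x)^\circ$. Moving the centroid of each co-disc to the origin gives the {\it centred Funk metric} and its reverse,
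$$
\Phi_+=\mathrm{Funk}_\Omega-\tfrac1{n+1}\,d\log\vol(\Omega-x)^\circ,\qquad \Phi_-(x,v)=\Phi_+(x,-v).
$$
Both are projectively invariant, and their average is the Hilbert metric. Invariant metrics of Funk type have also been considered by Danciger and Stecker (see~\cite{Re}).

\begin{result*}
Let $F$ be a projective Finsler metric of class $C^{1,\alpha}$, $\alpha>0$, on a closed connected manifold $M$ of dimension $n\ge2$. Then $M$, with its lines, is a quotient $\Omega/\Gamma$ by a group of projective transformations, and one of the following holds.
\begin{enumerate}
\item $\Omega=S^n$, and $F$ is a reversible projective metric plus an exact $1$-form.
\item $\Omega=\R^n$, the group $\Gamma$ is crystallographic, and $F$ is a $\Gamma$-invariant norm plus a closed $1$-form.
\item $\Omega$ is a bounded strictly convex domain, and
$$F=c_+\Phi_++c_-\Phi_-+\beta$$
for constants $c_\pm\ge0$ and a closed $1$-form $\beta$ on $M$.
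\end{enumerate}
\end{result*}

Conversely, every Finsler metric on this list is projective, and in case (3) the metrics $\Phi_\pm$ are $C^{1,\alpha}$ for some $\alpha>0$. The reversible metrics in case (1) are described by the theory of Busemann, Pogorelov and Szab\'o~\cite{Po,Sz}.

\begin{corollary*}
Let $(M,F)$ be as above.
\begin{enumerate}
\item[(a)] If $F$ is $C^2$, its geodesics are those of a Riemannian metric of constant curvature.
\item[(b)] If $F$ is reversible and $\pi_1M$ is not virtually abelian, then $F$ is a constant multiple of the Hilbert metric.
\item[(c)] In case (3), if $\Omega$ is not an ellipsoid, then $F$ is a reversible metric plus a $1$-form if and only if $c_+=c_-$.
\end{enumerate}
\end{corollary*}

Case (3) occurs with $\Omega$ not an ellipsoid in every dimension~\cite{JM}, and for $n\ge4$ it occurs on manifolds that carry no hyperbolic metric~\cite{Ka}. Thus {\it non-flat closed manifolds do carry essentially asymmetric projective metrics, and there the Funk metric accounts for all of the asymmetry}. No curvature hypothesis is made; for constant flag curvature see~\cite{LZ}. Some regularity is necessary, since hyperbolic surfaces carry many continuous projective metrics~\cite{BS,Bo}. We do not decide whether $C^1$ is enough.

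\section{Preliminaries}

A projective metric defines a measure on the space of lines, which is its symplectic form (see~\cite{AP05}) in low regularity. The idea in case (3) is to split this measure according to the Lebesgue decomposition of the distribution of forward endpoints. The F.~and M.~Riesz theorem and a shadow argument show that the singular part belongs to $\Phi_+$. An ergodic argument and an equality case of Brunn--Minkowski theory, in the spirit of~\cite{AP13}, show that the rest belongs to $\Phi_-$.

\begin{definition*}
A {\it projective integrand} on a convex domain $\Omega\subset\R^n$ is a continuous function $F(x,v)$, sublinear in $v$, that satisfies Hamel's equations $F_{x_iv_j}=F_{x_jv_i}$ in the sense of distributions on $v\neq0$.
\end{definition*}

Hamel's equations are equivalent to the Euler--Lagrange equations for lines. So projective metrics are projective integrands, and a $1$-form is one exactly when it is closed. Averaging over Euclidean motions close to the identity gives smooth projective integrands $F^\varepsilon$, on slightly smaller domains, that converge to $F$ locally uniformly.

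Suppose first that $F$ is smooth. By Hamel's equations and homogeneity, $Q(x,v)=F_{vv}(x+sv,v)$ does not depend on $s$. Hence $Q$ is a function of the line, defined even for $x\notin\Omega$. Moreover
$$\partial_{v_k}Q_{ij}(x,v)=(F_{v_iv_jv_k}+sF_{x_kv_iv_j})(x+sv,v)$$
is symmetric in $i,j,k$. Thus for every $x\in\R^n$ the form $Q(x,\cdot)$ is locally the Hessian of a convex homogeneous function. Passing to the limit in $F^\varepsilon$ gives four facts about an arbitrary projective integrand. We write $ds$ for Euclidean arclength along lines.

\smallskip
\noindent{\bf (A)} The fibre Hessian of $F$, as a measure on $\Omega\times S^{n-1}$, is $Q_F\otimes ds$. Here $Q_F$ is a Radon measure on the space of oriented lines meeting $\Omega$, with values in non-negative quadratic forms.

\smallskip
\noindent{\bf (B)} If $n=2$, then $Q_F$ is a scalar measure $\mu$. On the lines crossing $\{t=\mathrm{const}\}$ at $(y,t)$ with direction $(p,1)$ it equals $\partial_p^2F((y,t),(p,1))\,dy\,dp$. Integration in $p$ gives {\it Crofton's formula}: the lines crossing a segment from a given side have measure equal to its length for $F(x,v)+F(x,-v)$.

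\smallskip
\noindent{\bf (C)} Let $F_1,\dots,F_{n-1}$ be projective integrands, and let $D_i(x)$ be the convex set with support function $F_i(x,\cdot)$. The mixed area measures~\cite{Sc} define a measure on $\Omega\times S^{n-1}$,
$$\m(F_1,\dots,F_{n-1})=dx\;S(D_1(x),\dots,D_{n-1}(x);dv).$$
It has the form $\lambda\otimes ds$ for a measure $\lambda$ on lines. Indeed, in the smooth case its density is the mixed discriminant of the $Q_{F_i}$, and mixed area measures are weakly continuous. For any positive continuous metric $G$, the measure $G\m$ does not depend on the chart, and it is invariant under the flow along lines at unit $G$-speed.

\smallskip
\noindent{\bf (D)} Let $\Omega$ be bounded, with $C^1$ boundary and outer normal $\nu_b$. Parametrize lines by their forward endpoint $b$ and their unit direction $v$, so that the kinematic measure is $(\nu_b\cdot v)\,db\,dv$. Then
\begin{equation}\label{dis}
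Q_F=(\nu_b\cdot v)\,\varphi_b''(dv)\,\sigma(db),
\end{equation}
where $\sigma$ is a finite measure on $\partial\Omega$ and $\varphi_b$ is a convex homogeneous function on the half-space $\nu_b\cdot v>0$. Indeed, being a Hessian in $v$ is a linear condition, which passes to weak limits and to conditional measures.

\begin{definition*}
A measure of the form \eqref{dis} is {\it polynomial} if the restrictions of the $\varphi_b$ to the hyperplanes $A_b=\{v:\nu_b\cdot v=1\}$ are polynomials of bounded degree. It is {\it quadratic} if the degrees are at most two.
\end{definition*}

For a quadratic measure there are non-negative forms $h_b$ on $T_b\partial\Omega$ with
\begin{equation}\label{quad}
\varphi_b''(v)(e,e)=(\nu_b\cdot v)^{-3}\,h_b\big((\nu_b\cdot v)e-(\nu_b\cdot e)v\big).
\end{equation}
Write $Q_\pm=Q_{\Phi_\pm}$. The fibre gradient of the Funk metric at $(x,b-x)$ is $\nu_b/(\nu_b\cdot(b-x))$. Differentiating once more shows that $Q_+$ is quadratic, with $h_b\,\sigma(db)$ the second fundamental form of $\partial\Omega$, understood as a measure.

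We shall use two published theorems.

\begin{theorem*}[Benz\'ecri \cite{Bz}, Benoist \cite{Be00,Be04}]
Let a discrete group $\Gamma$ of projective maps act cocompactly on a bounded convex domain $\Omega$. If $\Omega$ is not strictly convex, one of its plane sections is a triangle. If it is strictly convex, then:
\begin{itemize}
\item $\partial\Omega$ is $C^{1,\alpha}$ for some $\alpha>0$, and it is $C^{1,1}$ only if $\Omega$ is an ellipsoid;
\item lines with the same forward endpoint, suitably parametrized, are asymptotic under the Hilbert geodesic flow;
\item the Zariski closure of $\Gamma$ contains $SL(n+1,\R)$ or a conjugate of $SO_0(n,1)$.
\end{itemize}
\end{theorem*}

In the strictly convex case $\Gamma$ therefore acts irreducibly on $\Lambda^2\R^{n+1}$.

\begin{theorem*}[{\cite[Theorem 7.6.8]{Sc}}]
Let $K,D\subset\R^n$ be convex bodies, where $K$ has interior points and $C^1$ boundary. If
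$$V(D,K,\dots,K)^2=V(D,D,K,\dots,K)\,V(K)>0,$$
then $D$ and $K$ are homothetic.
\end{theorem*}

\section{Proof of the Main Theorem}

We treat case (3) first. In \S\S3.1--3.3, $M=\Omega/\Gamma$ with $\Omega$ bounded and strictly convex, and $\alpha<1$ is so small that both $F$ and $\partial\Omega$ are $C^{1,\alpha}$.

\subsection{Plane sections}
The regularity of $F$ enters case (3) only through the following estimate. If the open segment from $x-w$ to $x+w$ lies in $\Omega$, then
\begin{equation}\label{U}
\|s\mapsto F(x+sw,w)\|_{C^{1,\alpha}[-1/2,1/2]}\le C,
\end{equation}
with $C$ independent of $x$ and $w$. Indeed, by cocompactness the $F$-speed of a line is a uniformly $C^{1,\alpha}$ function of Hilbert arclength. On $[-1/2,1/2]$, the derivatives of Hilbert arclength with respect to $s$ are bounded by universal constants.

Let $D$ be a plane section of $\Omega$, and let $\mu$ be the measure (B) of $F|_D$. Parametrize $\partial D$ by arclength $z$, with unit tangent $e(z)$ and outer normal $\nu(z)$. Give the coordinates $(z,p)$ to the line that leaves $D$ at $z$ in the direction $pe(z)+\nu(z)$. Fix an integer $N>1+1/\alpha$.

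\begin{lemma}\label{plane}
If $\chi$ is the $N$-th derivative of a function in $C_c^\infty(\R)$, then the measure $\mu_\chi(dz)=\int\chi(p)\,\mu(dz,dp)$ is absolutely continuous.
\end{lemma}

The model for this lemma is the behaviour of measures on the torus whose spectrum lies in two opposite quadrants (see~\cite{Ru}).

\begin{proof}
Let $\chi$ be supported in $[-A,A]$, $A\geq1$. For a small fixed $t_0>0$ and $r\ll t_0$, set $\kappa_r(z)=z^{-1}\one_{r<|z|<t_0}$. We shall show that $\mu_\chi*\kappa_r$ is bounded in $L^1$ as $r\to0$. The conjugate of $\mu_\chi$ is then a finite measure, and the lemma follows from the F.~and M.~Riesz theorem.

Given $z_0\in\partial D$, use coordinates $(y,t)$ centred at $z_0$, with axes $e(z_0)$ and $-\nu(z_0)$. Near the origin, $\partial D$ is a graph $t=h(y)$ with $0\le h(y)\lesssim|y|^{1+\alpha}$. Implied constants never depend on $r$ or $z_0$.

\smallskip
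{\it Step 1: $\int(1+|p|)^{-N}d\mu<\infty$.}
Let $R\ge1$. By the bound on $h$, a line with $|p|\le R$ contains a point at distance at least $\delta=cR^{-1-1/\alpha}$ from $\partial D$. The set of such points of $D$ is convex, and on it $F(x,v)\lesssim|v|/\delta$ by \eqref{U}. Crofton's formula gives $\mu(|p|\le R)\lesssim R^{1+1/\alpha}$.

\smallskip
{\it Step 2: an integral over $D$.}
Let $\rho$ be a smooth function that equals $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. Put
$$\rho_r(t)=\rho(t/r)-\rho(t/t_0),\qquad\psi(u)=\chi'(-u),$$
and let $G(y,t)=F(x,e(z_0))+F(x,-e(z_0))$ at the point $x=(y,t)$. Define
$$I_r(z_0)=\iint\rho_r(t)\,t^{-2}\psi(y/t)\,G(y,t)\,dy\,dt.$$
We claim that $I_r$ is bounded in $L^1(\partial D)$.

Let $w(t)$ be the distance from $(0,t)$ to the nearer end of the chord at height $t$. As $w(t)\gtrsim t^{1/(1+\alpha)}$, we may assume that $w(t)\ge2At$ for $t\le2t_0$. By \eqref{U}, for $|y|\le w/2$ the function $G(\cdot,t)$ differs from an affine function by $O(w^{-2-\alpha}|y|^{1+\alpha})$. Since $\psi$ annihilates affine functions,
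$$|I_r(z_0)|\lesssim\int_0^{2t_0}t^\alpha\,w(t)^{-2-\alpha}\,dt.$$

Let $\theta(z_0,s)\lesssim s^\alpha$ be the total curvature of the arc $|z-z_0|\le s$. If $2^{-j-1}\le w(t)\le2^{-j}$, then $t\lesssim2^{-j}\theta(z_0,2^{1-j})$. These values of $t$ therefore contribute at most a constant times
$$2^j\,\theta(z_0,2^{1-j})^{1+\alpha}\lesssim2^{-j\alpha^2}\,2^j\,\theta(z_0,2^{1-j}).$$
Since $\int\theta(z_0,s)\,dz_0=4\pi s$, the sum over $j$ is integrable. This proves the claim.

\smallskip
{\it Step 3: the same integral over lines.}
Write a line along which $t$ decreases as $y=q-t\tilde p$. By Crofton's formula, $I_r(z_0)=\int k_r\,d\mu$, where $k_r$ vanishes on all other lines and
$$k_r=\int\rho_r(t)\,t^{-2}\psi(q/t-\tilde p)\,dt=\frac1{|q|}\int_{qu>0}\rho_r(q/u)\,\psi(u-\tilde p)\,du.$$
Without the factor $\rho_r$, the last expression equals $\chi(\tilde p)/q$. More precisely,
\begin{equation}\label{kernel}
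k_r=\chi(\tilde p)\kappa_r(q)+E_r+E_{t_0},\qquad|E_s|\lesssim s^{-1}(1+|\tilde p|)^{-N-2},
\end{equation}
where $E_s$ vanishes unless the line contains a point $x=(y,t)$ with $s\le t\le2s$ and $|y|\le8At$.

To see this for $|\tilde p|\le2A$, note that $|u|\le3A$ in the integral. We have $k_r=O(1/r)$ for $|q|\le6Ar$, and $k_r=\chi(\tilde p)/q+O(1/t_0)$ for $6Ar<|q|\le6At_0$. For larger $|q|$ we have $k_r=0$. For $|\tilde p|>2A$, integrate by parts $N+1$ times in $u$. The derivative falling on $\rho(q/su)$ is $O(|\tilde p|^{-N-1})$, and it vanishes unless $s\le q/u\le2s$, in which case $|q|\asymp s|\tilde p|$.

Suppose that $E_s\ne0$ on the line $(z,p)$. If $t_0$ is small, the point $x$ above satisfies $\dist(x,\partial D)\gtrsim s$. It lies within $2s\sqrt{1+\tilde p^2}$ of the forward endpoint, so $|z-z_0|\lesssim s(1+|\tilde p|)$. Its distance to the tangent line at $z$ is at least $\dist(x,\partial D)$, so $1+|p|\lesssim1+|\tilde p|$. Hence
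$$|E_s|\lesssim(1+|p|)^{-N}\,s^{-1}(1+|z-z_0|/s)^{-2}.$$

Finally, suppose that $\chi(\tilde p)\kappa_r(q)$ or $\chi(p)\kappa_r(z-z_0)$ is non-zero. Then the line leaves $D$ near $z_0$ with bounded slope, and so
$$\tilde p=p+O(|z-z_0|^\alpha),\qquad q=(z-z_0)\big(1+O(|z-z_0|^\alpha)\big).$$
The two expressions differ by $O(|z-z_0|^{\alpha-1})$, except where $|z-z_0|\asymp s$ for $s=r$ or $s=t_0$. There they differ by $O(1/s)$. Altogether, for each line,
$$\int|k_r-\chi(p)\kappa_r(z-z_0)|\,dz_0\lesssim(1+|p|)^{-N}.$$
Integrating against $\mu$ and using Steps 1 and 2 completes the proof.
\end{proof}

\subsection{The singular part}
Write $Q_F$ as in \eqref{dis}. Choose a $\Gamma$-invariant Borel set $Z\subset\partial\Omega$ of area zero that carries the singular part of $\sigma$. Let $Q^s$ be the restriction of $Q_F$ to the lines with forward endpoint in $Z$.

\begin{lemma}\label{poly}
The measure $Q^s$ is polynomial.
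\end{lemma}

\begin{proof}
Consider flags consisting of a line $\ell$ in a plane $P$, and let $u$ be the unit normal of $\ell$ in $P$. The measure $Q_F(u,u)\,du$ on flags can be written in two ways:
$$\mu_P\,dP=c(b,\Pi)\;\partial_p^2\varphi_b(pe+\nu)\,dp\;d\Pi\;\sigma(db).$$
Here $\mu_P$ is the measure of $F|_P$, and $P=b+\Pi$. The vectors $e,\nu$ are the tangent and normal of $\partial(P\cap\Omega)$ at $b$, and $c$ is the length of the projection of $\nu_b$ to $\Pi$. The first expression is the kinematic formula and the second comes from \eqref{dis}. Both are immediate in the smooth case and pass to limits.

For almost every $P$, the set $Z\cap P$ has length zero. Test the identity against $\one_Z(b)g(b,\Pi)\chi(p)$, with $g$ arbitrary and $\chi$ as in Lemma~\ref{plane}. The left side gives zero. Hence, for $\sigma$-almost every $b\in Z$, the function $\varphi_b$ is a polynomial of degree at most $N+1$ on almost every line of $A_b$. By continuity this holds on every line, and so $\varphi_b|_{A_b}$ is a polynomial of degree at most $N+1$.
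\end{proof}

Call a measure $Q$ of the form \eqref{dis} {\it invariant} if $Q\otimes ds$ transforms under $\Gamma$ like the fibre Hessian of an invariant function. The measures $Q_F$, $Q_\pm$ and $Q^s$ are invariant. The next lemma is a matrix-valued form of Sullivan's shadow argument~\cite{Su}.

\begin{lemma}\label{shadow}
Let $Q_1,Q_2$ be invariant non-negative measures, with $Q_1$ polynomial and $Q_2\ne0$ quadratic. Then $Q_1\le CQ_2$ for some constant $C$. Moreover, $\Gamma$ acts ergodically on $\partial\Omega$ with respect to area.
\end{lemma}

\begin{proof}
Use the same $\sigma$ for both measures. For $x\in\Omega$, $e\in\R^n$, and $f\geq0$ homogeneous of degree $1-n$, put
$$Q_i[x,e,f]=\int_{\partial\Omega}f(b-x)\,\varphi_{i,b}''(b-x)(e,e)\;\nu_b\cdot(b-x)\;\sigma(db).$$
The substitution $x=b-sv$ shows that this is the disintegration of $Q_i(e,e)\otimes ds$ over $\Omega$. The coefficients of the polynomials $\varphi_{i,b}''$ are $\sigma$-integrable, so $Q_i[x,e,f]$ is continuous in $x$ when $f$ is continuous. Invariance therefore gives, at every $x$,
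\begin{equation}\label{inv}
Q_i[\gamma x,d\gamma_xe,f]=|\det d\gamma_x|\;Q_i[x,e,f\circ d\gamma_x]\qquad(\gamma\in\Gamma).
\end{equation}

For an open convex set $U\Subset\Omega$ and $x\in\overline\Omega\setminus\overline U$, let $S(x,U)\subset\partial\Omega$ be the set of endpoints of the rays from $x$ through $U$. On this set $\nu_b\cdot(b-x)\ge\dist(U,\partial\Omega)$. Put
$$m_i(x,U,e)=\int_{S(x,U)}\varphi_{i,b}''(b-x)(e,e)\,\sigma(db).$$
Fix $U$ with $\Gamma U=\Omega$. Then $m_1(x,U,e)\lesssim|e|^2$.

We claim that there is $U'\supset U$ such that $m_2(x,U',e)\gtrsim|e|^2$ for all $x$ near $\partial\Omega$. By lower semicontinuity and compactness, it suffices to show the following: for $x\in\partial\Omega$ and $e\ne0$, the function $\varphi_{2,b}''(b-x)(e,e)$ does not vanish for almost all $b\ne x$.

In homogeneous coordinates, let $\xi_b$ be the supporting functional at $b$, and regard $h_b$ as a form on $\ker\xi_b/\R(b,1)$. By \eqref{quad}, our function is a positive multiple of $h_b(\iota_{\xi_b}L)$, where $L=(x,1)\wedge(e,0)$. This last expression vanishes at $b=x$. Since $h_b\ge0$, the set
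$$\{L\in\Lambda^2\R^{n+1}:h_b(\iota_{\xi_b}L)=0\text{ for $\sigma$-almost all }b\}$$
is a linear subspace. It is proper because $Q_2\ne0$. It is $\Gamma$-invariant because, by \eqref{inv}, $\Gamma$ permutes the null spaces of the $h_b$. By irreducibility it is zero, and the claim follows.

Now fix $U''\Supset U'$, a point $o\in\Omega$, a vector $e$, and a continuous $f>0$. For large $T$, consider the elements $\gamma$ for which $\gamma U$ meets the Hilbert sphere of radius $T$ about $o$. The cones $C_\gamma$ over $\gamma U$ with apex $o$ cover all directions. The cones $C_\gamma'$ over $\gamma U'$ have multiplicity bounded independently of $o$ and $T$, because a ray meeting $\gamma U'$ does so within bounded distance of its point at distance $T$. By strict convexity, the cones over $\gamma U''$ become uniformly narrow as $T\to\infty$. On each of them $f$ is then within a factor $2$ of $l^{1-n}$, for some positive linear form $l$.

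The point $x=\gamma^{-1}o$ is close to $\partial\Omega$. The affine function $y\mapsto l(d\gamma_x(y-x))$ is positive on $U''$, so it varies by a bounded factor on $U'$. Hence $f(d\gamma_x(b-x))$ varies by a bounded factor on $S(x,U')$. Now \eqref{inv} and the bounds on $m_1$ and $m_2$ give
$$Q_1[o,e,f\one_{C_\gamma}]\lesssim Q_2[o,e,f\one_{C'_\gamma}].$$
Summing over $\gamma$ yields $Q_1[o,e,f]\le CQ_2[o,e,f]$, with $C$ independent of $o$, $e$ and $f$. This is the first assertion.

For the second, let $E\subset\partial\Omega$ be an invariant set of positive area. Repeat the argument with $f$ of degree $-n$, replacing $\varphi_{i,b}''(b-x)(e,e)\,\sigma(db)$ by $db$ for $i=1$ and by $\one_E\,db$ for $i=2$. The bounds on $m_1$ and $m_2$ are now evident, and we obtain $db\le C\one_E\,db$.
\end{proof}

\begin{lemma}\label{sing}
There is a constant $c_+\ge0$ such that $Q^s=c_+Q_+$.
\end{lemma}

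\begin{proof}
By Lemmas \ref{poly} and \ref{shadow}, $Q^s\le CQ_+$. The polynomials $\varphi_b|_{A_b}$ of $Q^s$ thus have bounded Hessians, so $Q^s$ is quadratic. Let $c_+$ be the largest number for which $Q^s-c_+Q_+\ge0$. If this difference were non-zero, Lemma~\ref{shadow} would show that it dominates a positive multiple of $Q_+$, contradicting the choice of $c_+$.
\end{proof}

\subsection{The absolutely continuous part}
Say that a measure on lines {\it has absolutely continuous endpoints} if it vanishes on the lines ending in any set of area zero. By Lemma~\ref{sing}, $F'=F-c_+\Phi_+$ is a $\Gamma$-invariant projective integrand, and $Q_{F'}=Q_F-Q^s$ has absolutely continuous endpoints.

\begin{lemma}\label{ac}
Locally on the space of lines, the distribution of forward endpoints under $\tr Q_-$ has bounded density. If $F_1$ is a projective integrand and $Q_{F_1}$ has absolutely continuous endpoints, then so does the measure $\lambda$ defined by $\m(F_1,\Phi_-,\dots,\Phi_-)=\lambda\otimes ds$.
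\end{lemma}

\begin{proof}
Fix a line $(b_0,v_0)$, a small neighbourhood $B$ of $b_0$ in $\partial\Omega$, and small caps $V\Subset V'$ about $v_0$. The reverse Funk metric depends only on backward endpoints. So near this line $Q_-$ does not change when $\Omega$ is replaced by the convex hull of $\Omega$ and a small ball about $b_0$. The point $b_0$ is interior to the new domain, and the new reverse Funk metric is bounded near it. Therefore
\begin{equation}\label{bound}
\int_{V'}\tr Q_-^\varepsilon(b,v)\,dv\le C\qquad\text{for $b\in B$ and small $\varepsilon$}.
\end{equation}
This proves the first assertion.

For smooth convex homogeneous functions on the cone over $V'$, the mixed discriminant $\mathcal D$ satisfies
$$\int_V\mathcal D(\varphi_1'',\dots,\varphi_{n-1}'')\,dv\lesssim\prod_i\int_{V'}\tr\varphi_i''\,dv.$$
To see this, normalize the factors on the right to be $1$ and restrict to an affine hyperplane. After subtracting affine functions, the $\varphi_i$ have bounded gradients on $V$. The left side is then bounded by a constant times the volume of the gradient image of $\sum\varphi_i$.

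Apply this inequality for each $b\in B$ to $Q_{F_1}^\varepsilon(b,\cdot)$ and $n-2$ copies of $Q_-^\varepsilon(b,\cdot)$. Use \eqref{bound}, integrate against a non-negative continuous function of $b$, and let $\varepsilon\to0$. We find that the endpoint distribution of $\lambda$ on $B\times V$ is dominated by a multiple of that of $\tr Q_{F_1}$ on $B\times\overline{V'}$.
\end{proof}

\begin{lemma}\label{three}
There are a constant $c_-\ge0$ and a closed $1$-form $\beta$ on $M$ such that $F'=c_-\Phi_-+\beta$.
\end{lemma}

\begin{proof}
Let $H$ be the Hilbert metric. By (C), the measures
$$H\m(F',\Phi_-,\dots,\Phi_-)\qquad\text{and}\qquad H\m(\Phi_-,\dots,\Phi_-)$$
descend to finite measures on the unit tangent bundle of $M$ that are invariant under the Hilbert geodesic flow. By Lemma~\ref{ac}, both have absolutely continuous endpoints.

We now use Hopf's argument. The upper forward Birkhoff average of a continuous function depends only on the forward endpoint, and it is $\Gamma$-invariant. By Lemma~\ref{shadow} it is constant off a set of endpoints of area zero. Birkhoff's theorem then shows that the first measure is a constant multiple $c_-$ of the second.

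Let $D$ and $K$ be the sets supported by $F'(x,\cdot)$ and $\Phi_-(x,\cdot)$. We have shown that
$$S(D,K,\dots,K;\cdot)=c_-S(K,\dots,K;\cdot)$$
for almost every $x$, and hence for every $x$ by continuity. Integrating the support functions of $K$ and $D$ gives
$$V(D,K,\dots,K)=c_-V(K),\qquad V(D,D,K,\dots,K)=c_-^2V(K).$$
If $c_-=0$, then $D$ is a point. If $c_->0$, note that $K$ has $C^1$ boundary because $\Omega$ is strictly convex. The equality case quoted in Section~2 makes $D$ a translate of $c_-K$. In both cases $F'-c_-\Phi_-$ is a $1$-form. It satisfies Hamel's equations, so it is closed.
\end{proof}

\subsection{The universal cover}
Now let $(M,F)$ be as in the Main Result. The transition maps between its charts preserve segments, so they are projective. Hence there is a developing map from the universal cover $\widetilde M$ to $S^n$. Any two points of $\widetilde M$ are joined by a shortest curve, and this curve is a segment.

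\begin{lemma}\label{convex}
The developing map is a diffeomorphism onto $S^n$ or onto a convex subset of an open hemisphere.
\end{lemma}

\begin{proof}
Fix $x\in\widetilde M$, and consider the open set of directions at $x$ whose rays attain spherical length $\pi$. The point reached at that moment is locally constant. By the first variation formula, so is the $F$-length of the segment. Since the flow along lines at unit $F$-speed is complete, each component of this set is also closed. If the set is non-empty, it therefore contains all directions, and the segments of length $\pi$ from $x$ fill a copy of $S^n$, which must be $\widetilde M$. Otherwise all segments have spherical length less than $\pi$. The developing map is then injective, and its image is convex and contains no antipodal points.
\end{proof}

For the next three lemmas assume the second alternative, and let $\Omega$ be the image. Replace $F$ by $F(x,v)+F(x,-v)$, with distance function $d$. Segments are the unique shortest curves.

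Let $\mathcal C\subset\R^{n+1}$ be the cone over $\Omega$, and let $W$ be the largest linear subspace of its closure. The {\it fibres} of $\Omega$ are the projectivizations of the sets $X+W$, $X\in\mathcal C$. They are affine spaces, and $\Gamma$ permutes them by affine maps. The Hilbert metric of $\mathcal C/W$ pulls back to an invariant seminorm $H$, with distance
$$d_H(X,Y)=\tfrac12\log\max\frac{\xi(X)\eta(Y)}{\xi(Y)\eta(X)},$$
where $\xi,\eta$ range over the linear forms that are positive on $\mathcal C$. By compactness, $H$ is comparable to the quotient of $F$ by the tangent spaces of the fibres.

We say that a subset has {\it subexponential growth} if its balls of radius $T$ can be covered by $e^{o(T)}$ unit balls, uniformly in the centre.

\begin{lemma}\label{fibres}
The fibres have subexponential growth, uniformly in the fibre.
\end{lemma}

\begin{proof}
It suffices to prove that for each $\varepsilon>0$ there is $C$ such that $F(y,u)\le Ce^{\varepsilon d(x,y)}F(x,u)$ whenever $x,y$ lie in a fibre and $u$ is a vector of that affine space. The growth bound then follows by comparing affine volumes.

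Parallel transport is a continuous linear cocycle over the flow of lines tangent to the fibres, whose phase space is compact modulo $\Gamma$. If the estimate fails, the Krylov--Bogolyubov argument gives an ergodic measure with a positive Lyapunov exponent. Take an Oseledets regular line $x+\tau v$, with arclength $s$. The parameter $\tau$ is unbounded in both directions, so $v$ has exponent zero and $|\tau|\leq e^{o(|s|)}$. Let $u$ be an Oseledets vector with positive exponent. Then $|\tau|F(x+\tau v,u)\to0$ as $\tau\to-\infty$, and by cocompactness
$$d\big(x+\tau v,\;x+\tau(v+u)\big)\to0.$$

But two distinct rays from $x$ cannot approach each other. To see this, let $x'\neq x$ lie on the extension of the first ray behind $x$. The path from $x'$ through $x$ and along the second ray has a corner, so it can be shortened by a fixed amount. This would give a path from $x'$ to a distant point of the first ray that is shorter than the segment.
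\end{proof}

The next lemma is in the spirit of the relation between entropy and volume growth~\cite{FM}.

\begin{lemma}\label{growth}
Let $\Omega_1$ be a section of $\Omega$ by a projective subspace of dimension at least two. Suppose that the maximum of $H/F$ on $T_x\Omega_1$ is bounded below by a positive constant independent of $x\in\Omega_1$. Then $\Omega_1$ does not have subexponential growth.
\end{lemma}

\begin{proof}
By cocompactness, choose a continuous $\Gamma$-equivariant family of norms $\|\cdot\|_X$ on $\R^{n+1}$, homogeneous of degree $-1$ in $X\in\mathcal C$, such that the unit ball about $X$ lies in $\mathcal C$. Let $B(X)\subset\Omega_1$ be the set defined by the ball of radius $1/4$ about $X$. It has bounded diameter and contains an $F$-ball of fixed radius.

Let $\m$ be the Liouville measure $F\m(F,\dots,F)$ on the unit tangent bundle of $\Omega_1$. By (C) it is invariant under the geodesic flow $\phi_t$. By compactness, its mass over each $B(X)$ lies between two positive constants. By hypothesis, the mean of $H$ over the unit sphere at each point is bounded below.

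Suppose that the growth is subexponential. Given $T$, there are concentric balls $B\subset B'$ whose radii differ by $T$ and whose masses differ by a factor of at most $2$. For $0\le t\le T$, the integral of $H\circ\phi_t$ over $B'$ is at least the integral of $H$ over $B$. Hence a fixed proportion of the vectors over $B'$ travel an $H$-distance $\gtrsim T$ in time $T$. By the pigeonhole principle there are $X_0,X_1$ with $R=d_H(X_0,X_1)\gtrsim T$ such that
\begin{equation}\label{lower}
\m\{v\text{ over }B(X_0):\phi_Tv\text{ lies over }B(X_1)\}\ge e^{-o(T)}.
\end{equation}

After rescaling $X_1$, choose forms $\xi,\eta$, positive on $\mathcal C$, with
$$\xi(X_0)=\eta(X_0)=1,\qquad\xi(X_1)=e^{-R},\qquad\eta(X_1)=e^R.$$
They have $X_0$-norm at most $1$. Choose a non-zero linear form $\zeta$ on the span of $\Omega_1$ that vanishes at $X_0$ and $X_1$. Since $\m$ is invariant under the flow and under reversal, we may exchange $X_0$ and $X_1$ if necessary and assume that $\|\zeta\|_{X_1}\le\|\zeta\|_{X_0}=1$.

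Let $Y_i$ lie in the ball of radius $1/4$ about $X_i$. The forms
$$\zeta'=\zeta-\frac{\zeta(Y_0)}{\xi(Y_0)}\,\xi,\qquad\eta'=\eta-\frac{\eta(Y_0)}{\xi(Y_0)}\,\xi$$
are covectors at $Y_0$. Their norms satisfy $\|\zeta'\|\ge2/3$ and $\|\eta'\|\lesssim1$, while $|\zeta'(Y_1)|\lesssim1$ and $\eta'(Y_1)\gtrsim e^R$. So from each point of $B(X_0)$, the set $B(X_1)$ is seen within an angle $\varepsilon=O(e^{-R})$ of a hyperplane.

Such a set of directions has measure $O(\varepsilon^\alpha)$. Indeed, in each of finitely many affine charts on the sphere of directions, $F$ is a convex $C^{1,\alpha}$ function $\varphi(p)$. The measure in question is comparable to the volume of the image under $\nabla\varphi$ of a bounded part of the slab $|p_1|\lesssim\varepsilon$. Convexity and the H\"older bound give
$$|\nabla\varphi(p)-\nabla\varphi(p')|^{1+1/\alpha}\lesssim\langle\nabla\varphi(p)-\nabla\varphi(p'),\,p-p'\rangle.$$
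Thus the image meets each line parallel to the first axis in a set of diameter $O(\varepsilon^\alpha)$.

It follows that the left side of \eqref{lower} is $O(e^{-\alpha R})$, which is a contradiction for large $T$.
\end{proof}

The last lemma follows arguments of Busemann~\cite{Bu} and of Croke and Schroeder~\cite{CS}.

\begin{lemma}\label{affine}
If $\Omega=\R^n$, then a subgroup of finite index in $\Gamma$ is a lattice of translations.
\end{lemma}

\begin{proof}
By Lemma~\ref{fibres}, the linear group $\Gamma$ has subexponential growth. By the theorems of Tits, Milnor and Wolf~\cite{Ti,Mi,Wo}, it is virtually nilpotent.

For $\gamma\ne1$, the displacement $\delta(x)=d(x,\gamma x)$ is a positive $C^1$ function, and it attains its minimum. At a critical point $x$, the first variation formula and strict convexity show that the points $\gamma^kx$ lie in order on a line. Hence every critical value of $\delta$ equals $\lim d(o,\gamma^ko)/k$, for any point $o$. In particular, cyclic subgroups are infinite and undistorted. A nilpotent subgroup $\Gamma_0$ of finite index is therefore abelian.

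For $\gamma\in\Gamma_0$, the function $\delta$ is $\Gamma_0$-invariant, so it also attains its maximum. It is therefore constant, and every point is critical. Thus $\gamma$ preserves a line through each point, and acts on it by a translation. As matrices of order $n+1$, this says that $(\gamma-1)^2=0$. Applying this to $\gamma_1$, $\gamma_2$ and $\gamma_1\gamma_2$ gives $(\gamma_1-1)(\gamma_2-1)=0$. So the linear parts of $\Gamma_0$ fix all the vectors $\gamma x-x$, and by cocompactness these vectors span $\R^n$.
\end{proof}

\begin{proof}[Proof of the Main Result]
Apply Lemma~\ref{convex}, and suppose first that $\Omega=S^n$. Smooth $F$ by convolution on $SO(n+1)$ and add the round metric. The result is a smooth, geodesically reversible Zoll metric, so its odd part is an exact form by~\cite{AP13}. In the limit, the odd part of $F$ is a closed form. It is exact on $M$ because $\Gamma$ is finite. This is case (1).

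Suppose next that $W\neq0$ and $\dim\R^{n+1}/W\ge2$. Let $\Omega_1$ be the union of the fibres over a line of the projectivization of $\mathcal C/W$. Mark the fibres at integer Hilbert distance from a given one. Each point of $\Omega_1$ is within bounded distance of a marked fibre, and a ball of radius $T$ meets $O(T)$ marked fibres. By Lemma~\ref{fibres}, $\Omega_1$ has subexponential growth. This contradicts Lemma~\ref{growth}.

If $\dim\R^{n+1}/W=1$, then $\Omega=\R^n$, and by Lemma~\ref{affine} the metric $F$ is periodic under a lattice. By Hamel's equations, its Fourier coefficient $F_k(v)$, $k\ne0$, has gradient parallel to $k$. So $F_k$ is a multiple of $k\cdot v$ on each side of the hyperplane $k^\perp$. Being $C^1$ off the origin, it is linear. Thus $F$ is its mean $F_0(v)$, which is a $\Gamma$-invariant norm, plus a closed form. This is case (2).

Finally, if $W=0$, then $\Omega$ is bounded in some affine chart, and $H$ is comparable to $F$. The Hilbert geometry of a triangle is a normed plane, so by Lemma~\ref{growth} no plane section of $\Omega$ is a triangle. Hence $\Omega$ is strictly convex, and Lemmas \ref{sing} and \ref{three} give case (3).
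\end{proof}

\begin{proof}[Proof of the Corollary]
Part (a) is clear in cases (1) and (2). In case (3), the sum $c_+\Phi_+(x,\cdot)+c_-\Phi_-(x,\cdot)$ is $C^2$ and both terms are convex. A term with non-zero coefficient is then $C^{1,1}$. So $\partial\Omega$ is $C^{1,1}$, and $\Omega$ is an ellipsoid.

For (b), symmetrize the formula in case (3).

For (c), the odd part of $F$ is $\frac12(c_+-c_-)(\Phi_+-\Phi_-)+\beta$. If $\Phi_+-\Phi_-$ is a $1$-form, then $Q_+=Q_-$. By Lemma~\ref{ac}, the second fundamental form of $\partial\Omega$ then has bounded density, and again $\Omega$ is an ellipsoid.
\end{proof}

\end{document}
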